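\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fz}{\mathfrak{z}}
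\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{Im}

\title[Uniformization of parabolic geometries]{Uniformization of parabolic geometries on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the compact K\"ahler manifolds which bear a holomorphic parabolic geometry, for every model and with no hypothesis on the curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We work in the complex analytic category unless we say otherwise, and our base manifolds are connected. A \emph{torus quotient} is a manifold with a finite unramified covering by a compact complex torus. We will determine which compact K\"ahler manifolds bear parabolic geometries. Here is one consequence.

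\begin{theorem}\label{thm:conformal}
Suppose that $M$ is a compact K\"ahler manifold of dimension $n\ge 3$ with a holomorphic conformal structure. Then $M$ is the quadric $Q^n$, or a torus quotient, or has the Lie ball as universal covering space.
\end{theorem}

\section{The main theorem}
\subsection{Definitions needed for the statement}

\subsubsection{Cartan geometries}
\begin{definition}
Let $H$ be a closed subgroup of a Lie group $G$. A \emph{$G/H$-geometry} on $M$ is a principal $H$-bundle $E\to M$ with an $H$-equivariant $\fg$-valued 1-form $\omega$ which is an isomorphism on each tangent space and reproduces the generators of the $H$-action. If $H\subset H'\subset G$ and $E\to M'$ is a $G/H'$-geometry, its \emph{lift} is the $G/H$-geometry $E\to E/H$.
\end{definition}

Write $E[W]=E\times_H W$ for an $H$-module $W$. The form $\omega$ identifies $TM$ with $E[\fg/\fh]$ and the Atiyah bundle $TE/H$ with $E[\fg]$. If $W$ is a $G$-module, $\omega$ induces a holomorphic connection on $E[W]$. Dividing $E$, $G$ and $H$ by the kernel of the action on $G/H$, we can always make the model \emph{effective} without changing $M$.

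\subsubsection{Generalized flag varieties}
A \emph{parabolic geometry} is one whose model is a generalized flag variety $G/P$, with $G$ connected and semisimple and $P$ parabolic; see \cite{CS}. An effective model is a product $\prod_i G_i/P_i$ with each $G_i$ simple of adjoint type and $P_i\neq G_i$. Grade $\fg=\bigoplus_j\fg^j$ by the sum of the coefficients of the noncompact simple roots. Then $\fp=\fl\oplus\fu$, where $\fl=\fg^0$ is the Lie algebra of a Levi factor $L$ and $\fu=\fg^{>0}$. The Killing form $\langle\ ,\ \rangle$ identifies $\fu$ with $(\fg/\fp)^*$. In an effective model, $L$ acts faithfully on $\fg^{1}$ and on $\fg^{-1}$. The factor $G_i/P_i$ is \emph{cominuscule} if $\fg_i$ has only the degrees $-1,0,1$; it is then a compact Hermitian symmetric space. If $\fs$ is a sum of root spaces, $\bar\fs$ is the sum of the opposite root spaces.

\subsubsection{Uniformizing domains}
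\begin{definition}\label{def:domains}
Suppose that $G$ is simple and $G/P$ is effective. A \emph{uniformizing domain} for $G/P$ is one of the following pairs $(X,A)$, where $A$ is a real Lie group acting on $X$.
\begin{enumerate}
\item \emph{Euclidean}, for any $G/P$. Here $X=\fg/\fp$, and $A$ is generated by the translations and a maximal compact subgroup of $L$.
\item \emph{Symmetric}, for cominuscule $G/P$. Here $X\subset G/P$ is the dual bounded symmetric domain in its Borel embedding, and $A\subset G$ is its stabilizer.
\item \emph{Kuga}, for $G=\operatorname{PSL}(n+1,\C)$ and $G/P=\PP^n$, $n\ge2$. Here $X=\{(\tau,z)\in\C\times\C^{n-1}:\im\tau>0\}$, and $A$ consists of the maps
\[
(\tau,z)\mapsto\left(\frac{a\tau+b}{c\tau+d},\ \frac{Oz+u\tau+w}{c\tau+d}\right)
\]
with $a,b,c,d$ real, $ad-bc=1$, $O\in \operatorname{O}(n-1,\R)$ and $u,w\in\R^{n-1}$.
\end{enumerate}
\end{definition}

\subsection{The main theorem}
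Every Cartan geometry on a compact K\"ahler manifold is lifted from a compact K\"ahler manifold with no rational curves (theorem~\ref{thm:drop} below). So it suffices to treat those.

\begin{theorem}\label{thm:main}
Suppose that $G/P=\prod_{i=1}^r G_i/P_i$ is an effective generalized flag variety and that $M$ is a compact complex manifold. The following are equivalent.
\begin{enumerate}
\item $M$ is K\"ahler, contains no rational curves, and bears a $G/P$-geometry.
\item $M=\Gamma\backslash(X_1\times\dots\times X_r)$, where $(X_i,A_i)$ is a uniformizing domain for $G_i/P_i$, and $\Gamma\subset A_1\times\dots\times A_r$ acts freely and properly discontinuously.
\end{enumerate}
\end{theorem}

The first step of the proof also gives a theorem about models which need not be parabolic.

\begin{theorem}\label{thm:maximal}
Suppose that
\begin{enumerate}
\item $H$ is maximal among the proper closed complex subgroups of a complex Lie group $G$, and
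\item the $H$-module $\fg/\fh$ is reducible, and
\item $E\to M$ is a $G/H$-geometry on a compact K\"ahler manifold.
\end{enumerate}
Then either $M=G/H$ is a generalized flag variety with its model geometry, or else $M$ is a torus quotient and $E[I]\subset T^*M$ is Frobenius for every submodule $I\subset(\fg/\fh)^*$.
\end{theorem}

\begin{remark}
The main theorem of McKay \cite{McKay} obtains $M=G/H$ when $M$ is projective and $E[I]$ fails to be Frobenius for some semicanonical module $I$. Theorem~\ref{thm:maximal} removes projectivity and semicanonicity, and also identifies $M$ in the Frobenius case.
\end{remark}

\begin{remark}
The closest earlier results are these. Kobayashi and Ochiai \cite{KO} and McKay \cite{McKayKE} treat K\"ahler--Einstein manifolds. Jahnke and Radloff classify the projective manifolds with a projective connection or a conformal structure, in dimension three \cite{JR1,JR2}, and in any dimension if the geometry is flat \cite{JR3,JR4}. The Kuga examples are theirs. Biswas and McKay \cite{BMflat} find fibrations on projective manifolds with flat geometries.

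McKay \cite{McKay25} classifies parabolic geometries on manifolds of general type. For projective manifolds in general, he leaves two undetermined cases: abelian group schemes with base and fiber of positive dimension, and counterexamples to the abundance conjecture. Theorem~\ref{thm:main} says exactly which fibrations occur. For simple $G$ there are none unless the model is $\PP^n$ with its full automorphism group. Proofs of abundance have recently been announced \cite{OA1,OA2}. We do not use them, since we construct the fibration directly from the geometry.
\end{remark}

\section{Rational curves and pseudoeffective line bundles}

\begin{theorem}[Biswas, McKay \cite{BMdrop,BMCY}]\label{thm:drop}
Every $G/H$-geometry on a compact K\"ahler manifold $M$ is the lift of a $G/H'$-geometry on a compact K\"ahler manifold with no rational curves, where $H'\subset G$ is closed and $H'/H$ is a generalized flag variety. If $c_1(M)=0$, then $M$ is a torus quotient.
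\end{theorem}

Chern classes are real, and $\kappa_M$ is the canonical bundle. We sometimes write line bundles additively.

\begin{theorem}[Ou {\cite[theorem 1.1]{Ou}}; Cao, P\u aun {\cite[corollary 5.2]{CaoPaun}}]\label{thm:psef}
If a compact K\"ahler manifold $M$ is not uniruled, then $\kappa_M$ is pseudoeffective, and so is the determinant of every torsion free quotient of every $(T^*M)^{\otimes a}$.
\end{theorem}

For projective $M$ this is in \cite{BDPP,CampanaPaun}.

\begin{theorem}[Demailly \cite{Demailly}]\label{thm:Demailly}
On a compact K\"ahler manifold, a subbundle of $T^*M$ with pseudoeffective determinant is Frobenius.
\end{theorem}

\begin{definition}
A parabolic geometry is \emph{minimal} if its model is effective and its base is a compact K\"ahler manifold with no rational curves.
\end{definition}

\begin{remark}\label{rem:characters}
The $P$-module $\fg^1=\fu/[\fu,\fu]$ has one irreducible summand for each noncompact simple root $\beta$. Let $\chi_\beta$ be its determinant. Every character of $P$ is a rational combination $\sum n_\beta\chi_\beta$, where $n_\beta$ is a positive multiple of the coefficient of $\beta$ in the expansion of that character in simple roots. In particular all $n_\beta>0$ for the character $\det\fu$, which gives $\kappa_M$. Each $E[\chi_\beta]$ is the determinant of a quotient of $T^*M$, so is pseudoeffective in a minimal geometry.
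\end{remark}

\begin{definition}
A meromorphic function on $M$ with polar divisor $D$ is \emph{subcanonical} if $N\kappa_M-D$ is pseudoeffective for some $N>0$.
\end{definition}

\begin{lemma}\label{lem:subcanonical}
Take a minimal parabolic geometry $E\to M$ and a meromorphic function $\phi$. Suppose that $\sigma\ne0$ and $\phi\sigma$ are both holomorphic sections of some $(T^*M)^{\otimes a}$, or of $E[U]$ for an irreducible $P$-module $U$. Then $\phi$ is subcanonical.
\end{lemma}
\begin{proof}
The section $\sigma$ vanishes along the polar divisor $D$, so $\cO(D)$ is a subsheaf of the bundle. In the first case, apply theorem~\ref{thm:psef} to the quotient by the saturation of $\cO(D)$.

In the second case let $\cG=E[\fg^1]$, a quotient of $T^*M$. Since $L$ is reductive and faithful on $\fg^1$, some $U\otimes(\det\fg^1)^{\otimes b}$, $b\ge0$, is a summand of some $(\fg^1)^{\otimes a}$. The same argument, applied to $\cG^{\otimes a}$, shows that $N\det\cG-D$ is pseudoeffective for some $N>0$. A multiple of $\kappa_M$ exceeds $\det\cG$ by a pseudoeffective class, by remark~\ref{rem:characters}.
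\end{proof}

\section{Models which are not cominuscule}

McKay \cite{McKay25} uses theorem~\ref{thm:Demailly} to reduce the structure group, and then applies Beauville's work on split tangent bundles \cite{Beauville}. We follow that strategy. The new point is that two distinct summands of the tangent bundle have proportional first Chern classes.

\begin{proposition}\label{prop:noncominuscule}
Suppose that $E\to M$ is a minimal parabolic geometry and that the factor $G_i/P_i$ is not cominuscule. Then $c_1(E[\chi])=0$ for every character $\chi$ of $P_i$.
\end{proposition}
\begin{proof}
Let $\fz$ be the top graded piece of $\fg_i$, of degree $k\ge2$. It is an irreducible $P$-module containing the highest root space. Let $\zeta$ be the trace of $\fp$ on $\fz$. By remark~\ref{rem:characters},
\begin{equation}\label{eq:zeta}
\zeta=\sum n_\beta\chi_\beta,\qquad n_\beta>0,
\end{equation}
summed over all noncompact simple roots of $\fg_i$. Write $\zeta=\langle Z,\cdot\rangle$ with $Z$ central in $\fl$.

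The line $\det\fz$ is a highest weight line of weight $\zeta$. So the normalizer of $\fz$, which contains $\fp$, is the sum of the nonnegative eigenspaces of $\ad Z$. The eigenspace of the largest eigenvalue $c>0$ contains $\fz$ and is irreducible under the centralizer $\fc$ of $Z$, so it equals $\fz$. Hence
\begin{equation}\label{eq:split}
\fg/\fp=\bar\fz\oplus\fw\oplus(\fc/\fc\cap\fp),
\end{equation}
where $\fw$ is the sum of the eigenspaces with eigenvalue in $(-c,0)$. If $\fw$ were zero, $\fz$ and $\bar\fz$ would generate $\fg_i$, and all degrees in $\fg_i$ would be multiples of $k$. So $\fw\neq0$.

By \eqref{eq:zeta} and theorem~\ref{thm:Demailly}, $E[\fz]\subset T^*M$ is Frobenius. So $\det E[\fz]$ has Bott's partial connection along the foliation $E[\fz^\perp/\fp]$. Since $E[\fg]$ is the Atiyah bundle, this partial connection is a linear form on $E[\fz^\perp]$ extending $\zeta$. Equivalently, it is a $P$-equivariant map $E\to(Z+\fu)/\fz\subset\fp/\fz$. The semisimple part of an element of $(Z+\fu)/\fz$ is conjugate to $Z$, and depends polynomially on that element because the eigenvalues are constant. We thus obtain a holomorphic reduction $E'\subset E$ to the stabilizer of $Z$ modulo $\fz$. This stabilizer is $P'=C_P(Z)\exp\fz$, where $C_P(Z)$ is the centralizer of $Z$.

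As $\exp\fz$ acts trivially on $\fg/\fp$, the group $P'$ preserves \eqref{eq:split}. So
\[
TM=E[\fz]^*\oplus\cW\oplus\cW_0 .
\]
On $\fc$, write $\tr_{\fw}=\langle Y-tZ,\cdot\rangle$, with $Y$ central in $\fc$ and orthogonal to $Z$. Evaluating on $Z$ gives $t>0$. The element $Y$ acts on $\fz$ as a scalar of trace $\langle Z,Y\rangle=0$, so $Y$ is fixed by $P'$. Therefore $\langle Y,\omega\rangle$ is an invariant holomorphic 1-form on $E'$ extending $\tr_\fw+t\zeta$. The Atiyah class of this character must vanish:
\[
c_1(\cW)=t\,c_1(E[\fz]^*).
\]

Now recall Beauville's observation. If $TM=\mathcal A\oplus\mathcal B$, the $\mathcal A$-component of the Lie bracket is a partial connection on $\mathcal A$ along $\mathcal B$. Hence $c_1(\mathcal A)$ lies in the summand $H^1(M,\mathcal A^*)$ of $H^1(M,T^*M)$. Our two proportional classes lie in different summands, so both vanish. By \eqref{eq:zeta}, a positive combination of the pseudoeffective classes $c_1(E[\chi_\beta])$ is zero, so each of them is zero.
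\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:maximal}]
If $M$ contains a rational curve, then $H'=G$ in theorem~\ref{thm:drop}, which is the first alternative. Suppose that it does not, and make the model effective. We claim that $c_1(E[\fw/\fh])=0$ for every $H$-submodule $\fw$ with $\fh\subset\fw\subset\fg$. Granting this, $M$ is a torus quotient by theorem~\ref{thm:drop}. On a torus, a subbundle of the tangent bundle with $c_1=0$ is translation invariant, hence bracket closed, and the theorem follows.

If $\fh$ has an $H$-invariant complement in $\fg$, then $E$ has a holomorphic connection and the claim holds. So assume that it has none. Then $\fh\ne0$, so $H$ is the normalizer of $\fh$, by maximality and effectiveness.

Suppose that $\fg$ has a nonzero $G$-invariant abelian ideal $\fa$. Then $\fa\not\subset\fh$. By maximality, any subspace invariant under $H$ and $\ad\fa$ is $G$-invariant. So $\fw\cap\fa$, $\fw+\fa$ and $\fa$ are $G$-modules, and their bundles have $c_1=0$. Hence $c_1(E[\fw])=0$. This applies to $\fw=\fh$ as well, and the claim follows.

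Otherwise $\fg$ is semisimple, and $\fh$ is algebraic, being its own normalizer. If $\fh$ were the Lie algebra of a reductive group, $\fh^\perp$ would be an invariant complement. So it has a unipotent radical. By Borel and Tits \cite{BT}, $\fh$ lies in a proper $H$-invariant parabolic subalgebra, and by maximality it equals that subalgebra. By effectiveness $G\subset\operatorname{Aut}\fg$. By maximality, $H$ permutes the simple ideals of $\fg$ transitively. If the factors were cominuscule, $\fg/\fh$ would be irreducible. So none is, and the claim follows from proposition~\ref{prop:noncominuscule}, on a finite covering of $M$ where the structure group becomes connected.
\end{proof}

\section{Killing fields}

A \emph{Killing field} is an infinitesimal automorphism of the geometry. Germs of Killing fields continue along all paths, so they form a local system $\fk$ of finite dimensional Lie algebras on $M$ \cite{Gromov,Dumitrescu}. Let $\fk(x)\subset T_xM$ be the space of their values at $x$. Except for the word ``subcanonical'', the next lemma is Dumitrescu's version \cite{Dumitrescu} of a theorem of Gromov. Biswas and Dumitrescu \cite{BDFujiki} use it to find torus fibrations on simply connected manifolds.

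\begin{lemma}\label{lem:invariants}
In a minimal parabolic geometry, there are subcanonical functions $\phi_1,\dots,\phi_l$ with $\bigcap_j\ker d\phi_j=\fk(x)$ at a general point $x$.
\end{lemma}
\begin{proof}
The curvature and its derivatives along the vector fields $\omega^{-1}(\fg)$, up to a given order, form an equivariant map $J$ from $E$ to an algebraic $P$-module. By Cartan's theorem on coframes, if the order is large, $\ker dJ$ is spanned by Killing fields at a general point. Let $W$ be the Zariski closure of $J(E)$. By Rosenlicht's theorem, there are finitely many $P$-invariant rational functions $\psi_j$ on $W$ whose differentials cut out the tangent spaces to the general orbits. The functions $\phi_j=\psi_j\circ J$ descend to $M$, and their differentials cut out $\fk(x)$.

The denominators of $\psi_j$ form a nonzero $P$-invariant ideal of $\C[W]$. Pick an irreducible submodule $U$ of this ideal. Evaluation of $U$ along $J$ is a section $\sigma\neq0$ of $E[U^*]$, and $\phi_j\sigma$ is holomorphic. Apply lemma~\ref{lem:subcanonical}.
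\end{proof}

\begin{theorem}[Zuo; Campana, Claudon, Eyssidieux {\cite[th\'eor\`eme 1]{CCE}}]\label{thm:CCE}
Suppose that $M$ is compact K\"ahler, and that $\varrho$ is a representation of $\pi_1(M)$ with torsion free image, Zariski dense in a semisimple group. Then there is a holomorphic surjection $s\colon M\to\Sigma$ with connected fibers onto a normal projective variety of general type (perhaps a point), so that $\varrho$ is trivial on the fundamental groups of the fibers.
\end{theorem}

Recall that a bundle on a compact K\"ahler manifold is \emph{numerically flat} if it is a successive extension of unitary flat bundles. Such bundles are semistable with vanishing Chern classes. Morphisms between them have constant rank and numerically flat kernels, and a quotient bundle with $c_1=0$ is again numerically flat \cite{DPS,Simpson}.

\begin{proposition}\label{prop:generic}
Suppose that $M$ bears a minimal parabolic geometry. After replacing $M$ by a finite unramified covering, there is a proper holomorphic submersion $h\colon M^\circ\to Y^\circ$ on a dense Zariski open set $M^\circ\subset M$ so that
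\begin{enumerate}
\item the fibers are torus quotients (perhaps points), and
\item there are $\dim Y^\circ$ algebraically independent subcanonical functions constant on the general fibers.
\end{enumerate}
\end{proposition}
\begin{proof}
Pass to a covering on which the Zariski closure of the monodromy of $\fk$ is connected and, by Selberg's lemma, the monodromy has torsion free image modulo the radical. Apply theorem~\ref{thm:CCE} to that image to get $s\colon M\to\Sigma$. Pluricanonical forms on a resolution of $\Sigma$ pull back to holomorphic tensors on $M$, so their ratios are subcanonical by lemma~\ref{lem:subcanonical}. Let $h\colon M\dashrightarrow Y$ be the Stein factorization of $(s,\phi_1,\dots,\phi_l)$. Then (2) holds.

For $y$ in a dense Zariski open set $Y^\circ$, the fibers $F_y\subset M$ are distinct irreducible compact subvarieties of the same dimension $d$. Moreover $F=F_y$ lies in a smooth fiber $S$ of $s$, and has tangent space $\fk(x)\cap T_xS$ at its general point $x$.

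The monodromy of $\fk$ on $S$ lies in a connected solvable group, so is triangular. Hence $\fk\otimes\cO_S$ is numerically flat. So is the kernel $\cK$ of its map to the trivial normal bundle of $S$. Local sections of $\cK$ give vector fields on $S$ tangent to $F$. They lift to the functorial resolution $\hat F\to F$, giving a generically surjective map $\cK|_{\hat F}\to T\hat F$, and so a nonzero map
\[
\kappa_{\hat F}\to\textstyle\bigwedge^d\cK^*|_{\hat F}.
\]
By semistability $\deg\kappa_{\hat F}\le0$. But $\hat F$ is not uniruled, so $c_1(\hat F)=0$ by theorem~\ref{thm:psef}. The displayed map is now a morphism of numerically flat bundles, so it vanishes nowhere. Thus $T\hat F$ is a quotient of $\cK|_{\hat F}$, and is numerically flat. By Yau's theorem $\hat F$ is a torus quotient.

The local flows of sections of $\cK$ are transitive on $\hat F$. So $F$ is a single orbit of those flows in $S$. Hence $F$ is smooth, $F=\hat F$, and the $F_y$ for $y\in Y^\circ$ are pairwise disjoint. The total transform under $h$ of a point of $F_y$ is connected and meets $Y^\circ$ only in $y$, so it equals $\{y\}$. Therefore $h$ is holomorphic and proper over $Y^\circ$. Shrink $Y^\circ$ to make it a submersion.
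\end{proof}

\section{Torus fibrations}

The next lemma is a relative form of the translation invariance of geometries on a torus, due to McKay and to Biswas and Dumitrescu; see \cite{BDtori}.

\begin{lemma}\label{lem:translation}
Suppose that $M\to U$ is a proper submersion onto a ball, with complex tori as fibers, and that $M$ bears a parabolic geometry with effective model. View the period lattice $\Lambda$ as a group of vertical holomorphic vector fields. Then $\Lambda$ consists of Killing fields.
\end{lemma}
\begin{proof}
The compact group $K=\Lambda_\R/\Lambda$ acts by biholomorphisms, simply transitively on each fiber $F$. For a $K$-equivariant holomorphic vector bundle, $\bar\partial$ acts by commuting operators on the finite dimensional space of invariant smooth sections over $F$. Call the bundle \emph{unipotent} if these operators are nilpotent for every $F$. Equivalently, on each $F$ it is an equivariant successive extension of equivariantly trivial line bundles. The bundle $TM$ is unipotent. Tensor operations, equivariant subquotients and equivariant extensions preserve unipotence.

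Since $K$ is compact, every holomorphic section over $F$ of a unipotent bundle is invariant. A line subbundle of degree zero over $F$ maps nontrivially to a trivial line bundle, so is spanned by a section, and is also invariant. Each $E[\chi_\beta]|_F$ is the determinant of a quotient of $T^*M|_F$, so has nonnegative degree. As $\kappa_M|_F$ is trivial, remark~\ref{rem:characters} shows that all characters of $P$ have degree zero on $F$.

By Chevalley's theorem, an algebraic linear group is the stabilizer of a line in a sum of tensor representations. We conclude as follows. If $W$ is an algebraic $P$-module and $E[W]$ carries a unipotent $K$-action, then the image of $E$ in the frame bundle of $E[W]$ is $K$-invariant. All bundles associated to that image by algebraic representations are then unipotent.

Apply this to $W=\fg/\fp$. The kernel $P^{(1)}$ of this representation lies in $\exp\fu$, and $K$ acts on $E/P^{(1)}$. The Atiyah bundle of $E/P^{(1)}$ is an extension of $TM$ by the adjoint bundle, so is unipotent, and $\omega$ identifies it with $E[\fg/\fp^{(1)}]$. The group $P$ acts faithfully on $\fg/\fp^{(1)}$, and even on $\fg/\fu$. Indeed if $x\in\fu$ has lowest term $x^j\ne0$, then $0\ne[x^j,\fg^{-j}]\subset\fl$. A second application lifts the $K$-action to $E$. Finally $\omega$ is a holomorphic section of the unipotent bundle $\Hom(TE/P,E[\fg])$, so it is invariant.
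\end{proof}

The two frame bundles in this proof also show that automorphisms and Killing fields are determined by their action on $M$.

\begin{theorem}[Siu \cite{Siu}]\label{thm:Siu}
Suppose that $D$ is a proper analytic subset of a complex manifold $X$, and that an open set $U\subset X$ meets every codimension one component of $D$. Every meromorphic map from $(X\setminus D)\cup U$ to a compact K\"ahler manifold extends meromorphically to $X$.
\end{theorem}

\begin{proposition}\label{prop:fibration}
Suppose that $M_0$ bears a minimal parabolic geometry. Then some finite Galois unramified covering $M\to M_0$ has a holomorphic submersion $f\colon M\to B$, with complex tori as fibers, with the following properties.
\begin{enumerate}
\item $B$ is projective with no rational curves, and $\kappa_M$ is the pullback of a big line bundle on $B$.
\item The period lattice $\Lambda$ consists of Killing fields on the universal covering $\tilde M$. The universal covering $\tilde B$ embeds in $\tilde M$ as a holomorphic section, and the flows give a diffeomorphism $\tilde B\times\Lambda_\R\to\tilde M$.
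\item Each $\gamma\in\pi_1(M_0)$ acts by $\gamma(b,v)=(\gamma b,\rho(\gamma)v+c(\gamma))$. The linear part $\rho$ preserves a symplectic form $\sigma$ on $\Lambda_\R$ which is K\"ahler on every fiber.
\end{enumerate}
\end{proposition}
\begin{proof}
Start with the covering $M$ of proposition~\ref{prop:generic}, and let $\pi=\pi_1(M)$.

\emph{The action.} Over a ball in $Y^\circ$, the translation subgroup of the fundamental group of the fiber defines a finite covering by a family of tori. The period lattices of these families form a local system $\Lambda$ of vector fields on $M^\circ$, and $\Lambda\subset\fk$ by lemma~\ref{lem:translation}. On $\tilde M$, the local system $\fk$ is constant, and the preimage $\tilde M^\circ$ of $M^\circ$ is connected. So $\Lambda$ is a group of commuting Killing fields defined on all of $\tilde M$, normalized by $\pi$.

Their flows define a holomorphic map to $M$, on $\Lambda_\C\times\tilde M^\circ$ and also near $\{0\}\times\tilde M$. By theorem~\ref{thm:Siu}, it extends meromorphically to $\Lambda_\C\times\tilde M$. It is holomorphic because $M$ has no rational curves. It lifts to a holomorphic action of $\Lambda_\C$ on $\tilde M$, in which $\Lambda$ acts by deck transformations.

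\emph{The product.} Pull back a K\"ahler form from $M_0$ and average it over $\Lambda_\R/\Lambda$, to get a $\pi$-invariant K\"ahler form $\sigma$ on $\tilde M$. For $v,w\in\Lambda_\R$, the 1-form $\sigma(\cdot,w)$ is closed and the function $\sigma(v,w)$ is constant. The resulting form on $\Lambda_\R$ is nondegenerate, as we see on $\tilde M^\circ$. Define $m\colon\tilde M\to\Lambda_\R$, up to a constant, by $\sigma(dm(\cdot),w)=\sigma(\cdot,w)$ for all $w$. Then $m(v\cdot x)=m(x)+v$. So $\tilde M=\tilde B\times\Lambda_\R$, where $\tilde B=m^{-1}(0)$, and $\pi$ acts as in (3).

The orbits are complex submanifolds by continuity. The tangent spaces of $\tilde B$ are their $\sigma$-orthogonal complements, so $\tilde B$ is also complex. The projection to $\tilde B$ is holomorphic, since $\Lambda_\R$ acts by biholomorphisms.

\emph{The covering.} The map $\tilde M/\Lambda\to\tilde B$ is proper, so $\pi/\Lambda$ acts properly discontinuously on $\tilde B$. Apply a $\Q$-linear retraction $\R\to\Q$ to $c$. We get a cocycle $c'\colon\pi\to\Lambda_\Q$ which is the identity on $\Lambda$. It has bounded denominators, as $\pi$ is finitely generated. So the subgroup $\pi'=(c')^{-1}\Lambda$ has finite index.

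Suppose that $\gamma\in\pi'$ fixes $b\in\tilde B$. Multiply $\gamma$ by an element of $\Lambda$ to arrange $c'(\gamma)=0$. Some positive power of $\gamma$ lies in $\Lambda$ and has $c'=0$, so is trivial. An affine map of $\{b\}\times\Lambda_\R$ of finite order has a fixed point, so $\gamma=1$. Hence $\pi'/\Lambda$ acts freely on $\tilde B$. Replacing $\pi$ by $\pi'$ gives the submersion $f$. Pass to a further finite covering to make $M\to M_0$ Galois, and shrink $\Lambda$ accordingly.

\emph{The base.} Since $\tilde B\subset\tilde M$, the manifold $B$ has no rational curves, and $\sigma$ induces a K\"ahler form on it. Let $\cV$ be the bundle of Lie algebras of the fibers, so that $\kappa_M=f^*(\kappa_B+\det\cV^*)$. The subcanonical functions of proposition~\ref{prop:generic} descend to $B$, and the sum $D$ of their polar divisors is big. So $B$ is K\"ahler and Moishezon, hence projective. Some $N(\kappa_B+\det\cV^*)-D$ has pseudoeffective pullback, so is pseudoeffective. This proves (1).

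By (1), $f$ is the Iitaka fibration of $M$, so the deck group of $M\to M_0$ permutes its fibers. Therefore $\pi_1(M_0)$ normalizes $\Lambda$ and preserves $\sigma$, which gives (3).
\end{proof}

\section{The Hodge bundle}\label{sec:Hodge}

Keep the notation of proposition~\ref{prop:fibration}. The flows identify $\tilde M$ holomorphically with the total space of $\cV$ over $\tilde B$. The local system $\Lambda_\R$ is a variation of Hodge structure polarized by $\sigma$, and $\sigma$ identifies the kernel of $\Lambda\otimes\cO_B\to\cV$ with $\cV^*$. The Kodaira--Spencer map
\[
\theta\colon\cV^*\to\Hom(TB,\cV)
\]
is symmetric: it is a section of $T^*B\otimes\Sym^2\cV$. By Simpson \cite{Simpson}, the Higgs bundle $(\cV^*\oplus\cV,\theta)$ is polystable of degree zero for every ample class, and its endomorphisms are flat endomorphisms of $\Lambda_\C$.

Until section~\ref{sec:proof} we assume that $\dim B>0$. We need a weak Arakelov inequality; compare Viehweg and Zuo \cite{VZ}.

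\begin{lemma}\label{lem:slopes}
For any ample class, all subsheaves of $\cV$ and of $\ker\theta$ have degree at most zero. If $\mu_{\max}(\cV^*)>0$, then $\mu_{\max}(\cV^*)<\mu_{\max}(T^*B)$.
\end{lemma}
\begin{proof}
The subsheaves in the first statement are Higgs subsheaves. For the second, let $\cW\subset\cV^*$ be the maximal destabilizing subsheaf, and $\cW'\subset\cV$ the image of $\cW\otimes TB$. Then $\cW\oplus\cW'$ is a Higgs subsheaf, so $\deg\cW'\le-\deg\cW<0$. Hence $0>\mu(\cW')\ge\mu(\cW)-\mu_{\max}(T^*B)$.
\end{proof}

\begin{lemma}
The line bundle $\kappa_B$ is ample.
\end{lemma}
\begin{proof}
It is nef by Mori's theorem. Let $k=\dim B$, and let $d$ be the rank of $\cV$. Pick an ample $\Q$-divisor $\alpha$ with $\kappa_B+\det\cV^*-\alpha$ effective. Let $\eta=\kappa_B+\varepsilon\alpha$ for rational $\varepsilon>0$. By theorem~\ref{thm:psef}, subsheaves of $T^*B$ have $\eta$-degree at most $\kappa_B\eta^{k-1}$. By the Khovanskii--Teissier inequality and lemma~\ref{lem:slopes},
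\[
(\alpha^k)^{1/k}(\eta^k)^{1-1/k}\le\alpha\eta^{k-1}\le(d+1)\kappa_B\eta^{k-1}\le(d+1)\eta^k .
\]
Letting $\varepsilon\to0$ gives $\kappa_B^k>0$. So $\kappa_B=\alpha'+D$ with $\alpha'$ ample and $D$ effective. For small $\varepsilon$, the cone theorem shows that $\kappa_B+\varepsilon D$ is nef, as $B$ has no rational curves. Adding $\varepsilon\alpha'$, we see that $(1+\varepsilon)\kappa_B$ is ample.
\end{proof}

Give $B$ its K\"ahler--Einstein metric. Measure slopes by $\kappa_B$, scaled so that the polystable bundle $TB$ has slope $-1$. By lemma~\ref{lem:slopes}, the Harder--Narasimhan slopes of $\cV$ lie in $(-1,0]$. By Bochner's formula, holomorphic tensors on $B$ with as many upper as lower indices are parallel.

The maps $(b,v)\mapsto(\gamma b,\rho(\gamma)v)$ are automorphisms of the geometry on $\tilde M$. So the restriction of $(E,\omega)$ to $\tilde B$ descends to a principal $P$-bundle $E_B\to B$ with a $\fg$-valued form $\omega$, and $E_B[\fg]$ has a holomorphic connection. The tangent bundle of $\tilde M$ along $\tilde B$ descends to
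\[
\cT=E_B[\fg/\fp]=\bigoplus_i\cT_i,\qquad\cT_i=E_B[\fg_i/\fp_i].
\]
Modulo $\fp$, the form $\omega$ embeds $TB$ in $\cT$ as a complement to $\cV$.

\begin{lemma}\label{lem:splitting}
Let $\cV_i=\cV\cap\cT_i$ and $\cS_i=\cT_i/\cV_i$. Then
\begin{enumerate}
\item $\cV=\bigoplus\cV_i$, and $\tilde B=\prod\tilde B_i$ isometrically, with $\cS_i$ tangent to $\tilde B_i$;
\item $\theta=\sum\theta_i$, with $\theta_i$ a section of $\cS_i^*\otimes\Sym^2\cV_i$;
\item for each $v\in\cV_i^*$, the endomorphism $\cT_i\to\cS_i\to\cV_i\subset\cT_i$ defined by $\theta_i(v)$ is the action of an element of $E_B[\fp_i]$;
\item if $G_i/P_i$ is not cominuscule, then $\cS_i=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Comparing slopes, every holomorphic map $\cV\to TB$ is zero. So the projections onto the $\cT_i$ preserve $\cV$, and $TB=\bigoplus\cS_i$. The $\cS_i$ are parallel. As $\tilde B$ has no flat de~Rham factor, each is the tangent bundle of a product of de~Rham factors. This proves (1).

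An element $v\in\cV^*_b\subset\Lambda_\C$ is a Killing field which vanishes on the fiber over $b$. Its linearization at $b$ kills $\cV$ and equals $-\theta(v)$ on $TB$. The linearization of a Killing field at a zero comes from $\fp$, and in particular preserves each $\cT_i$. So $\theta(v)\cS_i\subset\cV_i$. With the symmetry of $\theta$, this proves (2) and (3).

As smooth bundles, $f^*\cT_i\cong E[\fg_i/\fp_i]$, and $f^*$ is injective on real cohomology as $M$ is K\"ahler. In case (4), proposition~\ref{prop:noncominuscule} gives $\deg\cT_i=0$. Since $\deg\cV_i\le0$ and $\cS_i$ has slope $-1$, we must have $\cS_i=0$.
\end{proof}

\section{Cominuscule models}

Fix a factor with $\cS_i\ne0$, necessarily cominuscule. In the proofs in this section we omit the index $i$, so that $\fg=\fg^{-1}\oplus\fl\oplus\fg^1$ is simple, and $\cT=E_B[\fg^{-1}]$ is associated to a principal $L$-bundle. The first case is a variant of the K\"ahler--Einstein arguments of \cite{KO,McKayKE}.

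\begin{proposition}\label{prop:symmetric}
If $\cV_i=0$, then $\tilde B_i$ is the symmetric uniformizing domain $X_i$, and $\pi_1(M_0)$ acts on it through $A_i$.
\end{proposition}
\begin{proof}
Local reductions of structure group from $P$ to $L$ differ by a cocycle $\Upsilon$ with values in $E_B[\fg^1]=\cS^*$. On each, the $\fl$-component of $\omega$ is a connection on $\cS$. These connections differ by $\xi\mapsto\pm\ad[\xi,\Upsilon]$, where we first project $\xi\in TB$ to $\cS$. So the Atiyah class of $\cS$ is the image of a class in $H^1(B,\cS^*)$ under the bracket map $\cS^*\to T^*B\otimes\End\cS$.

The bracket map is parallel, so preserves harmonic forms. The curvature $R$ of $\cS$ is harmonic, because the metric is Einstein. Hence
\[
R(\xi,\bar\eta)=\ad[\xi,\beta(\bar\eta)]
\]
for some $\cS^*$-valued $(0,1)$-form $\beta$. The trace of the right hand side is $\frac12\langle\xi,\beta(\bar\eta)\rangle$, so $\beta$ is a nonzero constant multiple of the metric on $\cS$. Therefore $R$ is parallel, and $\tilde B_i$ is Hermitian symmetric of noncompact type. Since $[\fg^{-1},\fg^1]=\fl$, the formula identifies its complexified isometry algebra with $\fg^{-1}\oplus\fl\oplus\fg^1$. So $\tilde B_i=X_i$.

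The group $L$ is reductive and contains the scalars, so it is the stabilizer of tensors with as many upper as lower indices. Hence the $L$-structure on $\cS$ is parallel, and is identified with the standard one on $X_i$. Take a biholomorphism preserving this structure. After composition with an element of $A_i$ it fixes the origin. It is then linear in Harish-Chandra coordinates, and so lies in $L$.
\end{proof}

\begin{theorem}[Harder--Narasimhan reduction \cite{AAB,RR}]\label{thm:HN}
Take a principal bundle with connected reductive structure group $L$ on a polarized projective manifold. There is an element $\nu$ in the real span of the cocharacters of a maximal torus with the following property. Outside codimension two, the bundle reduces to the parabolic subgroup whose Lie algebra $\fl_{\ge0}$ is the sum of the nonnegative eigenspaces of $\ad\nu$. For every $L$-module, the eigenvalues of $\nu$ filter the associated bundle, and the graded piece with eigenvalue $t$ is semistable of slope $t$.
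\end{theorem}

\begin{proposition}\label{prop:Kuga}
If $\cV_i\ne0$, then $G_i=\operatorname{PSL}(n+1,\C)$ and $G_i/P_i=\PP^n$ for some $n\ge2$. Moreover $\cS_i$ is a line bundle, and $\theta_i\colon\cV_i^*\to\cS_i^*\otimes\cV_i$ is an isomorphism.
\end{proposition}
\begin{proof}
Apply theorem~\ref{thm:HN}. The eigenvalues of $\nu$ on $\fg^{-1}$ lie in $[-1,0]$. Let $\fz\subset\fg^1$ be the eigenspace with eigenvalue $1$, and $\fv\subset\fg^{-1}$ its annihilator, so that $\fg^{-1}=\bar\fz\oplus\fv$. The subbundle $\cV\subset\cT$ is associated to $\fv$. The stabilizer $Q\subset L$ of $\fv$ is parabolic, so the orbit of $\fv$ in the Grassmannian is closed. Hence $\cV$ defines a reduction to $Q$ over all of $B$. Let
\[
\fn=\{x\in\fl:[x,\fg^{-1}]\subset\fv,\ [x,\fv]=0\},
\]
with associated bundle $\cN\subset\Hom(\cS,\cV)$. Then $[\fn,\fz]=0$, and $\nu$ has positive eigenvalues on $\fn$. By lemma~\ref{lem:splitting}, $\theta$ maps $\cV^*$ to $\cN$.

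\emph{Step 1: $[\fn,\bar\fz]=\fv$.} Let $\fv'=[\fn,\fg^{-1}]=[\fn,\bar\fz]$, with associated bundle $\cV'$. By symmetry of $\theta$, we have $(\cV/\cV')^*\subset\ker\theta$, so $\deg(\cV/\cV')\ge0$. This degree is the trace of $\nu$ on $\fv/\fv'$, so $\nu=0$ there.

Suppose that $\fv'\ne\fv$. Then $0$ is the top eigenvalue of $\nu$ on the irreducible module $\fg^{-1}$, and its eigenspace is not contained in $\fv'$. Every nonzero $\fl_{\ge0}$-submodule contains the top eigenspace, so $\fv'=0$. Thus $\nu=0$ on $\fv$, while $\nu=-1$ on $\bar\fz$. So $\nu$ is not central in $\fl$, and its positive eigenspaces in $\fl$ lie in $\fn$. Since $\fl$ is faithful on $\fg^{-1}$, this contradicts $\fv'=0$.

\emph{Step 2: $\fa=\fn\oplus\fv$ is the abelian nilradical of a parabolic subalgebra of $\fg$.} It is abelian, since $[\fn,\fn]$ kills $\fg^{-1}$, and its elements are nilpotent. By step 1,
\[
[\fz,\fv]=[\fz,[\fn,\bar\fz]]=[\fn,[\fz,\bar\fz]]\subset[\fn,\fq]\subset\fn .
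\]
So the normalizer $\fr$ of $\fa$ contains $\fg^{-1}+\fq+\fz$, and is parabolic. An ideal of nilpotent elements lies in the nilradical, so $\fa\subset\fr^\perp$. By definition of $Q$, the orthogonal complement of $\fq$ in $\fl$ is $[\fz,\fv]$. Hence
\[
\fa\subset\fr^\perp\subset(\fg^{-1}+\fq+\fz)^\perp=\fv+[\fz,\fv]\subset\fa ,
\]
and these are equalities. In particular $\fq=\fq_0\oplus\fn$, with $\fq_0$ the Lie algebra of the Levi factor $Q_0$ of $Q$. The Levi factor of $\fr$ is $\fm=\bar\fz\oplus\fq_0\oplus\fz$, and $\fg=\bar\fa\oplus\fm\oplus\fa$.

\emph{Step 3: $\deg\cN+\deg\cV=0$.} We normalize the connection, much as Drinfeld and Sokolov \cite{DS} do on a curve. Let $\fe=\fn\oplus\bar\fv$. Give $\bar\fa,\fm,\fa$ the degrees $-1,0,1$, and add twice the original grading. We get a grading
\[
\fg=\bar\fz\oplus\bar\fe\oplus\fq_0\oplus\fe\oplus\fz
\]
in degrees $-2,\dots,2$. Our $P$-bundle is reduced to $\hat Q=Q\exp\fg^1$, whose Lie algebra $\hat\fq$ is the part of nonnegative degree. In each frame of this reduction, $\omega$ maps $\cS\subset TB$ onto a complement to $\bar\fe$ in $\fg/\hat\fq=\bar\fz\oplus\bar\fe$. That complement is the graph of an element of $\Hom(\bar\fz,\bar\fe)$.

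On these graphs $\exp\fz$ acts trivially, $Q_0$ acts linearly, and $\exp x$ for $x\in\fe$ acts as translation by $\ad x$. The map $\ad\colon\fe\to\Hom(\bar\fz,\bar\fe)$ is injective. Indeed $\fn$ embeds in $\Hom(\bar\fz,\fv)$ by faithfulness, and $\bar\fv$ embeds in $\Hom(\bar\fz,\bar\fn)$ because $\langle[x,\bar\fz],\fn\rangle=\langle x,\fv\rangle$ by step 1. Choose a $Q_0$-invariant complement to the image. The frames in which our graph lies in this complement form a holomorphic reduction to $Q_0\exp\fz$.

This group preserves the splitting $\fg=\bar\fa\oplus\fm\oplus\fa$. So the bundle associated to $\fa$ is a direct summand of $E_B[\fg]$, inherits a holomorphic connection, and has degree zero. It is an extension of $\cV$ by $\cN$.

\emph{Step 4: $\theta\colon\cV^*\to\cN$ is an isomorphism.} By lemma~\ref{lem:slopes} and step 3, the image has degree at least $\deg\cV^*=\deg\cN$. All slopes of $\cN$ are positive, so $\theta$ is generically surjective. By step 1, $\theta(\cV^*)\cS$ then spans $\cV$ at a general point. By symmetry, $\ker\theta$ annihilates that span, so $\theta$ is generically injective. As the degrees agree, its determinant has no zeros.

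\emph{Step 5: the model.} At a point of $B$, step 4 identifies $\fn$ with $\fv^*$. We get a symplectic form $\varpi$ on $\fa=\fn\oplus\fv$ with both summands Lagrangian. The symmetry of $\theta$ says precisely that $\bar\fz$ annihilates $\varpi$.

The top eigenspace $\fz$ is irreducible under $\fq_0$, so lies in one simple ideal $\fs$ of $\fm$. Let $Z\in\fs$ act by $-1,0,1$ on $\bar\fz,\fq_0,\fz$. It differs from the grading element of $\fg$ by a central element of $\fm$, which is scalar on the irreducible $\fm$-module $\fa$. So $Z$ acts by some scalar $t$ on $\fn$ and by $t-1$ on $\fv$. Its trace is zero, so $t=1/2$, and $Z$ annihilates $\varpi$. In a nontrivial irreducible $\fs$-module, the vectors killed by $\bar\fz$ have negative $Z$-eigenvalue. Therefore $\varpi$ is $\fs$-invariant.

The abelian nilradicals in simple Lie algebras are well known \cite[section 3.2]{CS}:
\[
\begin{array}{llll}
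\fg&[\fm,\fm]&\fa&\\ \hline
\mathfrak{sl}_{p+q}&\mathfrak{sl}_p\oplus\mathfrak{sl}_q&\C^p\otimes\C^q&\\
\mathfrak{so}_{p+2}&\mathfrak{so}_p&\C^p&p=3\text{ or }p\ge5\\
\mathfrak{sp}_{2p}&\mathfrak{sl}_p&\Sym^2\C^p&p\ge3\\
\mathfrak{so}_{2p}&\mathfrak{sl}_p&\bigwedge^2\C^p&p\ge5\\
E_6&\mathfrak{so}_{10}&\C^{16}&\\
E_7&E_6&\C^{27}&
\end{array}
\]
Outside the first row, $\fs=[\fm,\fm]$, and $\fa$ is irreducible and either orthogonal or not self dual. So we are in the first row, say with $\fs=\mathfrak{sl}_p$, and self duality forces $p=2$. Then $\dim\fz=1$ and $\dim\fv=q$. So $G/P$ is a Grassmannian of $\C^{q+2}$ of dimension $q+1$, that is, a projective space. Comparing ranks, $\cN=\Hom(\cS,\cV)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof that (1) implies (2)]
Call the given manifold $M_0$ and apply proposition~\ref{prop:fibration}. Say that $i$ is \emph{Euclidean} if $\cS_i=0$, \emph{symmetric} if $\cV_i=0$, and \emph{Kuga} otherwise. If $B$ is a point, all indices are Euclidean, and the assertions of parallelism below are vacuous. Proposition~\ref{prop:symmetric} deals with the symmetric indices.

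By lemma~\ref{lem:splitting}, $\Lambda_\C$ is a sum of complex subvariations $W_i$ with Higgs bundles $\cV_i^*\oplus\cV_i$. Suppose that $i$ is Kuga. The Higgs field along $\cS_i$ is nonzero on every irreducible summand of $W_i$, by proposition~\ref{prop:Kuga}, and is zero on all other $W_j$. Complex conjugation preserves this distinction, and nonisomorphic irreducible summands are orthogonal. So we have a $\sigma$-orthogonal sum of real variations
\[
\Lambda_\R=V_0\oplus\bigoplus_{i\text{ Kuga}}V_i,
\]
where $V_i$ complexifies to $W_i$, and $V_0$ to the sum of the Euclidean $W_j$. This sum is invariant under $\rho(\pi_1(M_0))$.

The period map of $V_0$ is constant. So $V_0$ is a Hermitian vector space, $\rho$ is unitary on it, and the sum of the Euclidean $\cT_i=\cV_i$ is the corresponding unitary flat bundle. Each summand is parallel. By remark~\ref{rem:characters}, the characters $\chi_\beta$ of a Euclidean $P_i$ have nonnegative degrees, and a positive combination of these is $\deg\cT_i^*=0$. So all characters of $P_i$ have degree zero. By Chevalley's theorem, the image of $E_B$ in the frame bundle of $\cT_i$ is defined by a line subbundle of degree zero in a unitary flat bundle, so it is parallel. Thus $V_0=\bigoplus\fg_i/\fp_i$, and $\rho(\pi_1(M_0))$ acts on each summand through a compact subgroup of the image of $P_i$. After conjugation this subgroup lies in our maximal compact subgroup of the Levi factor.

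Now let $i$ be Kuga, and let $q$ be the rank of $\cV_i$. Then $\tilde B_i$ is a disk, and the period map of $V_i$ factors through a map $p$ from this disk to Siegel space. Realize Siegel space as the symmetric $q\times q$ matrices of norm less than $1$, and move any chosen point of the disk and its image to the origins. By the Schwarz lemma, the singular values $s_j$ of $p'(0)$ are at most $1$. At that point, the Chern form of the Hodge metric on $\det\cV_i^*$ is $\frac12\sum s_j^2$ times the Chern form of the Poincar\'e metric on $\cS_i^*$. Proposition~\ref{prop:Kuga} gives $c_1(\cV_i^*)=\frac q2c_1(\cS_i^*)$. Integrating over $B$, we find that all $s_j=1$ everywhere.

After a unitary change of basis, $p'(0)=I$. The Schwarz lemma, applied to $e^*p(\cdot)e$ for each unit vector $e$, gives $p(\zeta)=\zeta I$. In half space coordinates, $p(\tau)=\tau I$. So $V_i=\R^q\oplus\R^q$, and $(\tau,u,w)\mapsto(\tau,u\tau+w)$ identifies $\tilde B_i\times V_i$ holomorphically with the Kuga domain. The stabilizer of $\{\tau I\}$ in $\operatorname{Sp}(2q,\R)$ is $\operatorname{SL}(2,\R)\cdot\operatorname{O}(q,\R)$, since an element fixing this curve pointwise is a unitary matrix $U$ with $UU^t=I$. Together with the translations by $V_i$, this stabilizer acts as $A_i$.

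Altogether $\tilde M=\tilde B\times\Lambda_\R=\prod X_i$. By proposition~\ref{prop:fibration}(3), $\pi_1(M_0)$ acts through $\prod A_i$.
\end{proof}

\begin{proof}[Proof that (2) implies (1)]
Each uniformizing domain $X$ is Stein, so $M$ has no rational curves. It suffices to find an $A$-invariant K\"ahler metric and an $A$-invariant geometry on each $X$. For the metrics take, respectively, a flat metric, the Bergman metric, and
\[
\sqrt{-1}\,\partial\bar\partial\left(\frac{|\im z|^2}{\im\tau}-\log\im\tau\right).
\]
The last potential is strictly convex in the imaginary parts, and $A$ changes it by pluriharmonic functions. In the symmetric and Kuga cases, $X$ is open in $G/P$ and $A\subset G$, so we restrict the model geometry. In the Euclidean case write $X=\fg^{<0}$, and take $E=X\times P$ with $\omega=\Ad(p)^{-1}dx+p^{-1}dp$. This is invariant under translations, and under $(x,p)\mapsto(\Ad(l)x,lp)$ for $l\in L$.
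\end{proof}

\section{Example: conformal structures}

\begin{proof}[Proof of theorem~\ref{thm:conformal}]
On a covering of degree at most two, a conformal structure determines a parabolic geometry modelled on $Q^n$, with $\fg=\mathfrak{so}_{n+2}$ simple and $P$ maximal \cite{CS}. If that covering contains a rational curve, it is $Q^n$ by theorem~\ref{thm:drop}, and the degree is one because $\chi(Q^n,\cO)=1$. Otherwise apply theorem~\ref{thm:main}. The model has no Kuga domain, and compact quotients of the Euclidean domain are torus quotients by Bieberbach's theorem.
\end{proof}

\section{Example: projective connections}

\begin{corollary}
A compact K\"ahler manifold of dimension $n\geq 2$ with a holomorphic projective connection is $\PP^n$, a torus quotient, a ball quotient, or a quotient of the Kuga domain. In particular it bears a flat holomorphic projective connection.
\end{corollary}
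\begin{proof}
Apply theorems~\ref{thm:drop} and~\ref{thm:main} to the model $\PP^n$. Each of its three uniformizing domains is an open subset of $\PP^n$ on which $A$ acts by projective transformations.
\end{proof}

\begin{remark}
Biswas and Dumitrescu \cite{BDproj} record this classification as open even for projective manifolds, and the last sentence as a consequence of a conjecture. The Kuga case occurs already for $n=3$ \cite{JR1}.
\end{remark}

\section{Example: maximal parabolic subgroups}

The conjecture which ends \cite{McKay} predicts that, if $P$ is maximal and $G/P$ is not cominuscule, the model is the only compact K\"ahler example. Translation invariant geometries on tori are known exceptions \cite{McKay25}. By theorem~\ref{thm:maximal}, up to finite coverings, tori are the only exceptions.

\begin{corollary}
Suppose that $G$ is simple, $P$ is a maximal parabolic subgroup, and $G/P$ is not cominuscule. A $G/P$-geometry on a compact K\"ahler manifold which is not a torus quotient is the model geometry on $G/P$.
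\end{corollary}

\section{Conclusion}

We have classified the manifolds, in terms of discrete subgroups of explicit real Lie groups. We have not classified all of the geometries on each of them. For instance, we do not decide whether every normal projective connection on a quotient of the Kuga domain is flat, as Biswas and Dumitrescu \cite{BDproj} prove for projective threefolds. Nor do we treat models $G/H$ with $H$ neither parabolic nor maximal. For those, the missing ingredient in the construction of the torus fibration is a substitute for the positivity in remark~\ref{rem:characters}.

\end{document}
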